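# Quasiminimality of elliptic functions and abelian exponential maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complex field, expanded by the exponential maps of all abelian varieties, is quasiminimal: every definable subset of $\mathbb C$ is countable or cocountable. In particular, Zilber's quasiminimality conjecture holds for the Weierstrass $\wp$-functions. The main step is a proof of exponential-algebraic closedness for all perfectly rotund varieties, for every abelian variety. Both results are unconditional.

## 1. Introduction

Zilber [Z] conjectured that the complex exponential field is isomorphic to his pseudo-exponential field. Of the axioms analysed in Kirby's note [K2], two are in doubt for $\mathbb C$. One is Schanuel's conjecture. The other is a Nullstellensatz, asserting that systems of exponential equations have solutions unless they are overdetermined. The motivating consequence of the axioms is quasiminimality. Bays and Kirby [BK] extended the programme to $\wp$-functions and simple abelian varieties, and showed that quasiminimality follows from the Nullstellensatz alone.

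Let $A$ be a complex abelian variety with Lie algebra $\mathfrak a$. Let $\Gamma_A\subset\mathfrak a\times A$ be the graph of $\exp$, and write $(z,w)$ for the coordinates. A *quotient* of $A$ means $Q=A/B$ with $B$ an abelian subvariety. A subscript $Q$ denotes the image in $Q$, in $\operatorname{Lie}Q$, or in their product.

An irreducible variety $V\subset\mathfrak a\times A$ is *rotund* if $\dim V_Q\ge\dim Q$ for all $Q$. It is *free* if $z_Q$ and $w_Q$ are nonconstant on $V$ for all $Q\ne0$. The Exponential-Algebraic Closedness conjecture (EAC) says that every free rotund variety meets $\Gamma_A$.

**Previous results.** For abelian varieties, EAC is known when $V\to\mathfrak a$ is dominant (Aslanyan–Kirby–Mantova [AKM]) and when $V=L\times W$ with $L$ linear (Gallinaro [G2]). For tori, the corresponding results are due to Brownawell–Masser [BM] and Gallinaro [G1], and Mantova–Masser [MM] treated the case where $z(V)$ is a curve. Aslanyan [As] recently proved the analogue for the $j$-function, which is not quasiminimal.

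Quasiminimality is known for blurred exponentiation [K3], for complex powers [GK], and for certain generic entire functions (see [K4]). It fails for some entire functions [D]. For elliptic exponentials it is part of [K3, Conjecture 8.2]. To my knowledge it was open for every single $\wp$-function.

**Theorem 1.** *The structure $(\mathbb C;+,\cdot,(\Gamma_A)_A)$, where $A$ ranges over all complex abelian varieties, is quasiminimal. In particular, the complex field with all Weierstrass $\wp$-functions is quasiminimal and does not define $\mathbb R$.*

**Theorem 2.** *Let $V\subset\mathfrak a\times A$ be irreducible, with $\dim V\ge\dim A$ and $z$ nonconstant on $V$. Suppose that $\dim V_Q>\dim Q$ for every quotient $Q\neq0,A$. Then $V\cap\Gamma_A$ is Zariski dense in $V$.*

Varieties of dimension $\dim A$ satisfying these strict inequalities are called *perfectly rotund*. They are the indecomposable systems, and every rotund variety of dimension $\dim A$ is a tower of them. Theorem 2 allows arbitrary iteration of exponentials and imposes no splitting or dominance condition. For simple $A$ it gives EAC in full.

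Two things are not proved here. The conjectures for $\mathbb G_m$ remain open, because our argument uses the compactness of $A$. We also do not prove EAC for varieties with $\dim V_Q=\dim Q$ for some $Q\ne0,A$; Theorem 1 does not need that case.

**Method.** We solve $w=\exp z$ one quotient at a time. On the partial solution set we keep a ball on which the next coordinates of $z$ vary at infinitely large scales. Magnifying the ball reduces the next equations to the linear case. Section 4 shows that suitable scales exist, and Section 5 determines the order of the equations.

Solving a limiting system and then perturbing is also the strategy of [G1] and [As]. Section 4 borrows from Federer's dimension reduction and Murota's combinatorial relaxation. Section 7 follows the method of [Z] and [BK].

## 2. Consequences of Ax's theorem

Gothic letters denote Lie algebras, with which tangent spaces are identified by translation. A subspace of $\mathfrak a$ is *rational* if it is the Lie algebra of an abelian subvariety. There are countably many rational subspaces, and each has a rational complement. Write $S\le Q$ if $S$ is a quotient of $Q$. The quotients form a lattice on which dimension is modular.

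"Generic" means generic over a countable field of definition of the data at hand, including all quotients. A bar denotes Zariski closure.

**Ax's theorem** ([Ax]; see also [K1]). *Let $X$ be a variety with morphisms $z:X\to\mathfrak a$ and $w:X\to A$, and put $\theta=w-\exp z$. Let $N\subset X$ be an irreducible locally closed analytic set on which $\theta$ is constant. Let $Q$ be the largest quotient with $z_Q$ constant on $N$. Then*
$$\dim\overline N\ge\dim N+\dim A-\dim Q.\tag{1}$$

If $X$ is irreducible and $N$ contains a generic point, then $\overline N$ lies in a generic fibre of $(z_Q,w_Q)$. Hence
$$\dim\overline N\le\dim X-\dim X_Q.\tag{2}$$

**Lemma 2.1.** *Suppose that $X$ is irreducible, that no $z_Q$ with $Q\ne0$ is constant on $X$, and that some $N$ as above is Zariski dense. Then there is a smooth dense Zariski open set $X^\circ$ on which $\theta$ is a submersion and every germ of a fibre of $\theta$ is Zariski dense in $X$. It can be defined over any algebraically closed field of definition of $X,z,w$.*

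*Proof.* The differential $d\theta$ is algebraic. Shrink $X$ so that it is smooth, $d\theta$ has constant rank, and $\ker d\theta$ is spanned by regular vector fields $\partial_i$. Some fibre germ is Zariski dense, so (1) shows that $\theta$ is a submersion.

A linear form in $z$ is constant on the fibre germ at $x$ exactly when all its iterated $\partial_i$-derivatives of positive order vanish at $x$. The condition that this happens only for forms constant on $X$ is Zariski open in $x$, and it holds on the dense germ. Wherever it holds, (1) gives density. ∎

A *block* is an abelian variety $B$ together with a function on its quotients of the form $c(Q)=\dim Q-\dim W_Q$, where $W\subset B$ is irreducible. We call $W$ a *model*. A subspace $T\subset\mathfrak b$ is *admissible* if $\dim Q-\dim T_Q=c(Q)$ for all $Q$. Generic tangent spaces of models are admissible.

For quotients $S\le U$ of $B$, the group $\ker(U\to S)$ with the function $c(Q)-c(S)$ is again a block. A translated component of a generic fibre of $W_U\to W_S$ is a model. Thus a flag of quotients *refines* a block into several blocks. If $T$ is admissible, so are the pieces of its associated graded space $\operatorname{gr}T$.

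A *pattern* $\mathcal P$ is a finite list of blocks $(B_j,c_j)$. Its space is $\mathfrak v=\bigoplus\mathfrak b_j$. Its admissible subspaces are the sums $T=\bigoplus T_j$ with each $T_j$ admissible. They have codimension $d(\mathcal P)=\sum c_j(B_j)$. A subspace $L\subset\mathfrak v$ is *transverse* to $\mathcal P$ if $L+T=\mathfrak v$ for some admissible $T$.

**Lemma 2.2.** *Let $(B,c)$ be a block, $\mathfrak w$ a vector space, and $E\subset\mathfrak b\oplus\mathfrak w$ a subspace. Let $T$ be a generic tangent space of a model $W$. Then $E\to\mathfrak b/T\oplus\mathfrak w$ has rank*
$$\min_Q\big(\dim E_Q+c(B)-c(Q)\big),$$
*where $E_Q$ is the image of $E$ in $\operatorname{Lie}Q\oplus\mathfrak w$.*

*Proof.* Replacing $E$ by $E\cap\mathfrak b$ lowers both quantities equally, so assume $\mathfrak w=0$. Projecting to $\operatorname{Lie}Q/T_Q$ shows that the rank is at most each term. On $X=E\times W$, the fibre of $\theta$ through a generic point has dimension $\dim(E\cap T)$. So (1) and (2) give a quotient $Q$ with
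$$\dim E-\dim(E\cap T)\ge\dim E_Q+c(B)-c(Q).\qquad∎$$

**Lemma 2.3.** *A subspace $L$ is transverse to $\mathcal P$ if and only if $\dim L_Q\ge\sum c_j(Q_j)$ for every product $Q=\prod Q_j$ of quotients of the $B_j$. In that case, if $\mathcal P$ refines $\mathcal P_0$, then $L+\operatorname{gr}T=\mathfrak v$ for a generic tangent space $T$ of any product of models of $\mathcal P_0$.*

*Proof.* The inequalities are clearly necessary. Regard the product of the models as one variety in an abelian variety with one flag. Each graded piece $T_j$ of $T$ is then a generic tangent space of a model of $B_j$, given the earlier pieces. Apply Lemma 2.2 to the blocks in reverse order. The rank of $L\to\bigoplus\mathfrak b_j/T_j$ is therefore
$$\min_Q\Big(\dim L_Q+d(\mathcal P)-\sum c_j(Q_j)\Big).\qquad∎$$

The next lemma is a version of Gallinaro's theorem [G2]. We include a proof of the form we need.

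**Lemma 2.4.** *Let $C$ be an abelian variety and $\Lambda\subset\mathfrak c$ a subspace lying in no proper rational subspace. Let $W\subset C$ be closed and irreducible, with $\Lambda+T_wW=\mathfrak c$ at some smooth point. Then $W\cap(a+\exp\Lambda)$ is Zariski dense in $W$ for every $a\in C$.*

*Proof.* We may assume $a=0$. Choose $L\subset\Lambda$ with $L\oplus T_wW=\mathfrak c$. The Euclidean closure $G$ of $\exp\Lambda$ is a real torus, with Lie algebra $\mathfrak g$.

Let $\mu$ be the pullback of an invariant volume form on $C/G$. Let $\eta$ be an invariant form coming from $\mathfrak c/L$ that restricts to a volume form on $\mathfrak g/L$. Then $\eta\wedge\mu$ comes from a volume form on $\mathfrak c/L$. Holomorphic maps preserve orientation, so $\int_W\eta\wedge\mu\ne0$.

The class of $\mu$ can be supported arbitrarily near $G$. Hence the class of $\eta$ is nonzero on every neighbourhood of $W\cap G$ in $W$, and so on the compact subanalytic set $W\cap G$ itself. Subanalytic chains compute homology [H], so $\eta$ is nonzero on some stratum. This gives a real analytic germ $M\subset\mathfrak g$ that is submersive over $\mathfrak g/L$ and satisfies $\exp M\subset W$.

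Let $N$ be the smallest complex analytic germ containing $M$. It is irreducible, lies in $\mathfrak h=\mathfrak g+i\mathfrak g$, and is generically submersive over $\mathfrak h/L$. Let $\mathfrak b$ be the smallest rational subspace with a coset containing $N$. Then $\mathfrak h\subset\mathfrak b+L$. So $\mathfrak b+\mathfrak g=\mathfrak b+L$ is complex and is the Lie algebra of a closed subgroup, hence is rational. It contains $\Lambda$, so it equals $\mathfrak c$.

Since $N$ lies in a coset of $\mathfrak h\cap\mathfrak b$, (1) gives
$$\dim\overline{\exp N}\ge\dim N+\dim\mathfrak b-\dim(\mathfrak h\cap\mathfrak b)\ge\dim\mathfrak h/L+\dim\mathfrak c/\mathfrak h=\dim W.$$
As $\overline{\exp M}=\overline{\exp N}$, the set $W\cap G$ is Zariski dense in $W$. Finally, take any smooth point $w\in W\cap G$ with $\Lambda+T_wW=\mathfrak c$. The subgroup $\exp\Lambda$ passes arbitrarily close to $w$, so it meets $W$ arbitrarily close to $w$. ∎

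## 3. Standard parts

We work in a nonprincipal ultrapower and usually omit stars. *Definable* means definable with parameters in ${}^*\mathbb R_{\rm an}$. The restriction of $\exp$ to a ball of finite radius, with any centre, is definable.

For positive hyperreals, $a\ll b$ means that $a/b$ is infinitesimal. They have the same *order*, written $a\asymp b$, if $a/b$ and $b/a$ are finite. We write $\operatorname{st}X$ for the set of standard parts of the nearstandard points of $X$. We use four known facts.

**(O1)** If $X$ is definable, its set of standard points and $\operatorname{st}X$ are definable in $\mathbb R_{\rm an}$, and $\dim\operatorname{st}X\le\dim X$ [MS, vdD].

**(O2)** The definable closure of $\mathbb R$ and finitely many hyperreals is an elementary substructure with countably many orders. For one positive infinite element $s$, the orders are those of $s^q$ with $q\in\mathbb Q$ [vdD].

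**(O3)** Let $X$ be a definable closed complex analytic set of pure dimension $m$ in a standard manifold. Its volume is locally bounded, so $\operatorname{st}X$ is analytic of pure dimension $m$, or empty [Bi]. Let $f$ be an internal holomorphic map to $\mathbb C^l$, finite on a standard neighbourhood of $p$. If $\operatorname{st}X\cap\{\operatorname{st}f=0\}$ has dimension $m-l$ at $p$, then near $p$ it equals $\operatorname{st}(X\cap\{f=0\})$ [TW].

**(O4)** A closed analytic subset of a complex algebraic variety that is definable in $\mathbb R_{\rm an}$ is algebraic [PS].

Near any smooth point of $\operatorname{st}X$, the set $X$ in (O3) has a *sheet*: a definable holomorphic map from the unit ball $\mathbb B^m$ into $X$ whose standard part is an open embedding into $\operatorname{st}X$. Indeed, a suitable standard projection makes $X$ locally a finite branched cover. By (O1), some standard ball misses the branch locus, and we take a connected component above that ball.

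**Lemma 3.1.** *Let $g(\sigma,R)\ge0$ be a definable function bounded by a hyperreal. Let $\sigma$ range over any set of standard points and $R$ over all hyperreal tuples. If $g$ takes a positive value, then it takes a value of maximal order.*

*Proof.* Put $G(\sigma)=\sup_Rg(\sigma,R)$. On standard points with $G>0$, the relation $G(\sigma)\asymp G(\sigma')$ is definable in $\mathbb R_{\rm an}$ by (O1). It has countably many classes by (O2), hence finitely many by definable choice. Choose an allowed $\sigma$ with $G(\sigma)$ of maximal order, and then $R$ with $g(\sigma,R)\ge G(\sigma)/2$. ∎

## 4. Transversality at large scales

Fix an abelian variety $C$, a linear surjection $F:\mathfrak c\to\mathbb C^k$, and a pattern $\mathcal P$ with space $\mathfrak v$ and $d=d(\mathcal P)$. Let $Y\subset C\times\mathfrak v$ be a closed subvariety of pure dimension $k+d$. We allow $Y$ to be a nonstandard member of a standard algebraic family.

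Call $Y$ *transverse* if, for some smooth point $y$ and standard admissible $T$, the map
$$T_yY\longrightarrow\mathbb C^k\times\mathfrak v/T$$
induced by $F$ is an isomorphism. Equivalently, $T_yY\to\mathbb C^k$ is onto, and the image $L_y\subset\mathfrak v$ of its kernel is a complement of $T$. For standard $Y$, Lemma 2.3 applies to $L_y$.

A *scaling* $D$ consists of a standard decomposition of each $\mathfrak b_j$ into rational subspaces, with a positive hyperreal *radius* for each summand. It acts on $\mathfrak v$ by multiplying each summand by its radius. We freely replace radii by others of the same order, and so assume that radii of the same order are equal.

Dividing out the summands whose radius exceeds a given bound defines a flag of quotients of each block. This gives a refinement $\mathcal P_D$, whose space we identify with $\mathfrak v$. For standard admissible $T$ we have $\operatorname{st}(D^{-1}T)=\operatorname{gr}T$. If $D'$ is a scaling for $\mathcal P_D$, then $DD'$ is a scaling for $\mathcal P$.

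**Lemma 4.1.** *If an internal subspace $L$ is complementary to a standard admissible subspace, then $\operatorname{st}(D^{-1}L)$ is transverse to $\mathcal P_D$ for some scaling $D$.*

*Proof.* Let $\alpha(D,T)\le1$ be the absolute determinant of orthonormal bases of $D^{-1}L$ and $D^{-1}T$ taken together. By Lemma 3.1, choose $D$ and a standard admissible $T$ with $\alpha$ of maximal order.

Suppose $L_0=\operatorname{st}(D^{-1}L)$ is not transverse. Lemma 2.3 gives a product quotient $Q$ of $\mathcal P_D$ with
$$\dim(L_0)_Q+\dim(\operatorname{gr}T)_Q<\dim Q.$$
Let $D_\nu$ act by $1$ on the kernel of $\mathfrak v\to\operatorname{Lie}Q$, and by $1/\nu$ on a blockwise rational complement.

For standard $\nu$, the map $D_\nu^{-1}$ multiplies the determinant by $\nu^{\dim Q}$. It multiplies the volumes of the two bases by $O(\nu^{\dim(L_0)_Q})$ and $O(\nu^{\dim(\operatorname{gr}T)_Q})$. So $\alpha(DD_\nu,T)\ge\epsilon\nu\,\alpha(D,T)$ for a fixed standard $\epsilon>0$. By overspill this holds for some infinite $\nu$, contradicting maximality. ∎

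For a possibly nonstandard $x\in\mathfrak v$, put
$$Y_{x,D}=\operatorname{st}\{(w,\xi):(w,x+D\xi)\in Y\}.$$
By (O1), (O3) and (O4), this is algebraic of pure dimension $k+d$, or empty. Call $(x,D)$ *good* if $Y_{x,D}$ is transverse for $F$ and $\mathcal P_D$.

**Proposition 4.2.** *If $Y$ is transverse, then for every hyperreal $P$ there is a good pair $(0,D)$ with all radii at least $P$.*

We need two observations first.

**Width.** Fix a standard closed ball $\Omega\subset\mathfrak c$ whose interior maps onto $C$. For $0<\rho\le1$, say that $(x,D)$ *has width $\rho$* if the following holds for some standard admissible $T$ and standard $\epsilon>0$. The image of
$$\{(u,\xi):u\in\Omega,\ |\xi|\le1/\epsilon,\ (\exp u,x+D\xi)\in Y\}$$
under $(u,\xi)\mapsto(Fu,\ \xi\bmod D^{-1}T)$ contains the product of a ball of radius $\rho$ and a ball of radius $\epsilon$.

This containment is definable in all its parameters, so Lemma 3.1 applies to it. Moreover, *a pair is good if and only if it has a standard width.* If it has a standard width, take standard parts and use Sard's theorem. Conversely, if it is good, then by Lemma 2.3 transversality is witnessed by $\operatorname{gr}T$, for any generic tangent space $T$ of a product of models. Now (O3) shows that the image contains a standard ball.

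**Enlargement.** Suppose the proposition holds for a standard variety $Y'$, giving a good pair $(0,D')$ with infinite radii. Let $X$ be an internal set with $Y'\subset\operatorname{st}X$. We allow $X$ to have further coordinates, which are not scaled.

By transfer there are standard scalings $D_\nu$, with the decomposition and ordering of radii of $D'$, such that $D_\nu^{-1}Y'\to Y'_{0,D'}$. Their radii, and the ratios of larger to smaller radii, tend to infinity. After passing to a subsequence, every point of $Y'_{0,D'}$ with $|\xi|\le\nu$ lies within $1/\nu$ of $D_\nu^{-1}X$. By overspill,
$$\operatorname{st}(D_\nu^{-1}X)\supset Y'_{0,D'}\tag{3}$$
for all sufficiently small infinite $\nu$.

If $D'$ is a scaling for $\mathcal P_D$, then also $\mathcal P_{DD_\nu}=(\mathcal P_D)_{D'}$ for small infinite $\nu$. In particular, *if $(x,D)$ is good and the proposition holds for $Y_{x,D}$, then $(x,DD_\nu)$ is good, and all radii have been multiplied by infinite factors.*

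*Proof of Proposition 4.2.* We use induction on $\dim C$.

**Step 1. If $Y$ is transverse at $y=(w,x)$, then some $(x,D)$ is good.**

Apply Lemmas 4.1 and 2.3 to $L_y$, and multiply the resulting scaling by a sufficiently small hyperreal. By the internal inverse function theorem, $(x,D)$ then has some positive width. By Lemma 3.1, choose $D$ with a width $\rho$ of maximal order. Suppose that $\rho\ll1$.

Let $f$ be the centre of the ball of radius $\rho$. Consider the standard part of
$$\{(u,\ (Fu-f)/\rho,\ \xi):(\exp u,x+D\xi)\in Y\},$$
with $u$ in a neighbourhood of $\Omega$. By Sard's theorem it contains a connected complex manifold $N$ mapping submersively to $\mathbb C^k\times\mathfrak v/\operatorname{gr}T$. Since $\rho\ll1$, the function $Fu$ is constant on $N$.

Let $u_0+\mathfrak c'$ be the smallest coset of a rational subspace containing $u(N)$. Write $\mathfrak c=\mathfrak c'\oplus\mathfrak c''$. Choose coordinates $F=(F',F'')$ on $\mathbb C^{k'}\times\mathbb C^{k''}$ with $F'(\mathfrak c')=\mathbb C^{k'}$ and $F''(\mathfrak c')=0$. Define
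$$X=\Big\{\Big(u'',\,w',\,\frac{F''(u_0+u'')-f''}{\rho},\,\xi\Big):\ (\exp(u_0+u'')+w',\ x+D\xi)\in Y\Big\},$$
where $u''\in\mathfrak c''$, $|u''|<1$ and $w'\in C'$. This set has pure dimension $k+d$.

The fibre of $\operatorname{st}X$ over $u''=0$ is algebraic by (O4), and it contains the natural image $N'$ of $N$. After shrinking $N$, we may assume that $N'$ is a manifold, submersive over $\mathbb C^{k''}\times\mathfrak v/\operatorname{gr}T$. Put $Y'=\overline{N'}$, so that $\dim Y'\le k+d$.

On a smooth dense open subset of $Y'$, the algebraic form $F'dw'$ has constant rank. It vanishes on $N'$, so an open part of $N'$ lies in a leaf $N''$ of its kernel. On $N''$, a branch of $\log w'$ lies in a coset of $\mathfrak c'\cap\ker F$, but in no coset of a proper rational subspace of $\mathfrak c'$. By (1),
$$\dim Y'+\dim C'-k'\ge\dim N''+\dim C'.$$
Thus the rank is $k'$. At a general point of $N'$, the tangent space of $Y'$ therefore surjects onto $\mathbb C^{k'}\times\mathbb C^{k''}\times\mathfrak v/\operatorname{gr}T$.

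So $\dim Y'=k+d$, and $Y'$ is transverse for $C'$, $F'$ and the pattern $\mathcal P_D$ with one extra block. The extra block is any abelian variety with Lie algebra $\mathbb C^{k''}$, modelled by a point.

If $C'=C$, a translate of $Y'$ is a component of $Y_{x,D}$. Then $(x,D)$ is good, contradicting the maximality of $\rho$.

If $C'\ne C$, the proposition holds for $Y'$ by induction. Apply (3), and write $D_\nu=(D_1,D_2)$ on $\mathbb C^{k''}\oplus\mathfrak v$. The standard part of $D_\nu^{-1}X$ has a transverse component. Apply (O3) at a general point of it, using $F'(u_0+u''+\log w')$ as the first $k'$ coordinates. After translating $u$ into $\Omega$ by a period, we find that $(x,DD_2)$ has a width of the order of
$$\min\big(1,\ \rho\cdot(\text{smallest radius of }D_1)\big)\gg\rho.$$
This is again a contradiction. So $\rho\asymp1$, and $(x,D)$ is good.

**Step 2. If $Y$ is standard, some $(0,D)$ with infinite radii is good.**

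This conclusion is all that enlargement requires. Let $H\subset\mathfrak v$ be the largest linear subspace with $Y+H=Y$. We use induction on $\operatorname{codim}H$, for all patterns simultaneously.

Take a generic tangent space $T$ of a product of models, and then a generic $p\in\mathfrak v$. The locus where $Y$ is transverse for $T$ dominates $\mathfrak v/T$. So it contains a semialgebraic arc $(w(s),x(s))$ with
$$x(s)\in sp+T\qquad(s\to+\infty).$$
The coordinates of $x$ are Puiseux series in $1/s$. Choose $M$ with $|x(s)|\le s^M$, and fix an infinite $s$.

By Step 1 and Lemma 3.1, choose a good pair $(x(s),D)$ for which the minimum of $s^M$ and the radii has maximal order. By (O2), we may take $D=D(s)$ with radii that are rational powers of $s$.

On $\mathfrak v/H$ put $\|v\|=\operatorname{dist}(D^{-1}v,D^{-1}H)$. In suitable standard coordinates, $\|v\|\asymp\max_i|v_i|s^{-q_i}$. Let $\lambda=\|sx'(s)\|$.

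*We claim that $\lambda$ is finite.* Suppose not. Then the smallest radius is $\ll s^M$. For standard real $a$, put $s_a=s(1+a/\lambda)$. Each coordinate on $\mathfrak v/H$ satisfies
$$x_i(s_a)-x_i(s)=(1+o(1))\,a\,sx_i'(s)/\lambda .$$
Hence $D^{-1}(x(s_a)-x(s))$ is infinitely close to $av$ modulo $D^{-1}H$, for a fixed standard unit vector $v$ orthogonal to $H_0=\operatorname{st}(D^{-1}H)$.

The elements $s$ and $s_a$ have the same type over $\mathbb R_{\rm an}$, and $D(s_a)D(s)^{-1}\approx1$. Therefore
$$Y_{x(s),D(s)}=Y_{x(s_a),D(s_a)}=Y_{x(s),D(s)}-av.$$
This variety is algebraic, so it is invariant under $H_0+\mathbb Cv$. The induction hypothesis applies to it, and enlargement contradicts the maximality of $D$. This proves the claim.

A Puiseux series minus its constant term has the same order as $s$ times its derivative. So $\|x(s)-x_0\|$ is finite for some standard $x_0$. Since $Y+H=Y$, the pair $(x_0,D)$ is good.

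Let $\mathfrak v_1$ be the sum of the summands with radius at least $s$. We have $sx'(s)\in sp+T$, and $\lambda$ is finite. Dividing by $s$ shows that $p\in\mathfrak v_1+H+T$. There are only countably many possibilities for $\mathfrak v_1$, and $p$ is generic. Hence
$$\mathfrak v_1+H+T=\mathfrak v.\tag{4}$$
This is a Zariski open condition on $T$. So we may choose $T$ again, satisfying (4) and witnessing a standard width for $(x_0,D)$.

Let $\widetilde D$ be obtained by replacing each radius $R$ by $\max(R,s)$, and let $\mathbb B$ be the unit ball of $\mathfrak v$. By (4), modulo $T$ the set $\widetilde D\mathbb B$ lies in a finite multiple of $D\mathbb B+s(\mathbb B\cap H)$. Since $Y+H=Y$, the pair $(x_0,\widetilde D)$ has a standard width. Its radii are infinite and $x_0$ is standard, so $(0,\widetilde D)$ is good.

**Step 3. The general case.**

Take $x$ as in Step 1, and increase $P$ so that $P\ge1+|x|$. Choose a good $(x,D)$ for which the minimum of $P$ and the radii has maximal order. By Step 2 and enlargement, no radius is $\ll P$. After multiplying $D$ by a standard constant, $(0,D)$ is as required. ∎

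## 5. The order of the equations

Let $V$ be as in Theorem 2, let $V^\circ\subset V$ be dense and open, and put $n=\dim A$. We must find a point of $V^\circ\cap\Gamma_A$.

If $\dim V>n$, a generic hyperplane section $V'$ is irreducible, meets $V^\circ$, and has $z$ nonconstant. It also satisfies $\dim V'_Q=\min(\dim V_Q,\dim V')$ for all $Q$. We may therefore assume $\dim V=n$.

For quotients $S\le U$, let $X_{S,U}$ be the Zariski closure of the image of $V$ under $(w_S,z_U)$, and put
$$\delta(S,U)=\dim X_{S,U}-\dim S.$$
The hypotheses imply that no $z_Q$ with $Q\ne0$ is constant. They also imply that $\delta(S,U)>0$, except that $\delta(0,0)=\delta(A,A)=0$.

Suppose $S\ne A$. The fibre $N$ of $\theta_S=w_S-\exp z_S$ through a generic point of $V$ has dimension at least $n-\dim S$. By (1) and (2), its associated quotient $Q\le S$ satisfies $\dim V_Q\le\dim Q$. So $Q=0$ and $N$ is Zariski dense. Lemma 2.1 therefore applies to $\theta_S$ on $X_{S,U}$, and gives an open set $X^\circ_{S,U}$. We also put $X^\circ_{A,A}=V^\circ$.

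Define
$$\gamma(S)=\min\Big\{\sum_i\delta(S_i,S_{i+1}):\ S=S_0\le S_1\le\dots\le S_l=A\Big\}.$$
Then $\gamma(S)=\min_{U\ge S}(\delta(S,U)+\gamma(U))$. Call $(S,U)$ *tight* if $U$ attains this minimum.

Transcendence degree is submodular, so $\delta$ is submodular on pairs. Taking meets and joins of chains, padded with copies of $A$, shows that $\gamma$ is submodular. Consequently, if $(S,U)$ and $(S',U')$ are tight and $S\le S'$, then $(S,U\wedge U')$ and $(S',U\vee U')$ are tight.

So there is a largest quotient $S^+$ with $(S,S^+)$ tight, and $S\mapsto S^+$ is monotone. Also $0^+\ne0$, since initial zeros can be deleted from a chain.

**Lemma 5.1.** *Let $(S,U)$ be tight and $S\le S'\le U$. Put $U'=(S')^+$, so that $U\le U'\le U^+$. Put $C=\ker(S'\to S)$ and $B=\ker(U'\to U)$.*

1. *The group $C$ with the function $Q\mapsto\gamma(S)-\gamma(Q)$, for $S\le Q\le S'$, is a block. We denote it by $[S,S']$.*
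2. *Let $L\subset\mathfrak c$ be complementary to an admissible subspace. Then all fibres of $X_{S',U'}\to X_{S,U}$ over a dense open set, translated into $C\times\mathfrak b$, are transverse for $F:\mathfrak c\to\mathfrak c/L$ and the block $[U,U']$. One admissible subspace works for all of them.*

*Proof.* We prove (1) by descending induction on $\dim S$. It is trivial if $S'=S$. Otherwise $U>S$, so $[U,U']$ is a block by induction, applied to the tight pair $(U,U^+)$. Once (1) is proved, $[U,U']$ is a block in all cases.

Choose independently a generic point $y\in X_{S',U'}$ and a generic tangent space $T'$ of a model of $[U,U']$. Let $Y$ be the fibre through $y$, and $E=T_yY$. For $S\le Q\le S'$, put $\mathfrak w=\operatorname{Lie}\ker(Q\to S)$. By Lemma 2.2, the rank of $E\to\mathfrak w\oplus\mathfrak b/T'$ is
$$\min_{U\le Q'\le U'}\big(\dim X_{Q,Q'}-\dim X_{S,U}+\gamma(Q')-\gamma(U')\big).$$
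Since $U\le Q^+\le U'$, the minimum is attained at $Q^+$. Using tightness, the rank equals
$$\dim\mathfrak w+\dim\mathfrak b/T'-\big(\gamma(S)-\gamma(Q)\big).$$

Taking $Q=S$ shows that $Y\to\mathfrak b/T'$ is a submersion at $y$. Let $W\subset C$ be the closure of the image of the component through $y$ of its fibre. The formula for general $Q$ says that $W$ has codimension function $\gamma(S)-\gamma(Q)$. This proves (1).

By Lemma 2.3, $L$ is complementary to a generic tangent space of $W$. So $E\to\mathfrak c/L\oplus\mathfrak b/T'$ is onto. The two sides have the same dimension, because $(S,U)$ and $(S',U')$ are tight. Being an isomorphism is a Zariski open condition on $y$, which proves (2). ∎

## 6. Proof of Theorem 2

Let $(S,U)$ be tight, with $S\ne A$, and put $e=\delta(S,U)$. A *chart* for $(S,U)$ consists of a definable holomorphic map
$$x=(w_S,z_U):\mathbb B^e\to X_{S,U},$$
a flag $S=Q_0<\dots<Q_r=U$, and hyperreals $1=R_0\ll R_1\ll\dots\ll R_r$, subject to three conditions.

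* **(C1)** We have $w_S=\exp z_S$, and the image of $x$ is internally Zariski dense.
* **(C2)** For $0\le j\le r$, the map $(z_{Q_j}(t)-z_{Q_j}(0))/R_j$ is finite. For $j\ge1$, its standard part is then a holomorphic map $\zeta_j$ into $\mathfrak q_j=\operatorname{Lie}\ker(Q_j\to Q_{j-1})$.
* **(C3)** At some point, the image of $d\zeta=(d\zeta_1,\dots,d\zeta_r)$ is transverse to the pattern $([Q_{j-1},Q_j])_j$.

This pattern has $d=\gamma(S)-\gamma(U)=e$. So there are admissible $T_j$ such that, outside a proper analytic subset of the ball,
$$d\zeta:\mathbb C^e\longrightarrow\bigoplus\mathfrak q_j/T_j\quad\text{is an isomorphism.}\tag{5}$$
In particular, $x$ is generically an immersion. The restriction of a chart to a standard subball is again a chart.

There is a trivial chart for $(0,0)$. From it we construct a chart for $(0,0^+)$. From any other chart we construct either a chart with larger $S$ or a nonstandard point of $V^\circ\cap\Gamma_A$. By transfer, this proves Theorem 2.

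### Case A: $(\zeta_1)_{S'}$ is constant for some $S<S'\le Q_1$

By Lemma 2.3, $\gamma(S)\le\gamma(S')$. On the other hand,
$$\gamma(S')\le\delta(S',U)+\gamma(U)\le\delta(S,U)+\gamma(U)=\gamma(S).$$
So $(S',U)$ is tight and $\delta(S',U)=e>0$. In particular $S'\ne A$. By dimension, $X_{S',U}$ is the whole preimage of $X_{S,U}$ in $S'\times\operatorname{Lie}U$.

Choose a standard $t_0$ where (5) holds. On a small standard ball about $t_0$, the oscillation of $z_{S'}$ is bounded by some $R'$ with $1\le R'\ll R_1$. Shrink this ball by the factor $R'$. By Cauchy's estimates, $z_{S'}$ now has finite oscillation. So $x'=(\exp z_{S'},z_U)$ is a definable map into $X_{S',U}$.

By (C1), no $z_Q$ with $0\ne Q\le S'$ is constant on the ball. Ax's theorem, transferred, shows that $x'$ has Zariski dense image.

Use the flag $S'\le Q_1<\dots<Q_r$, omitting $Q_1$ if it equals $S'$, and the scales $R_j/R'$. The new $d\zeta$ at the centre is a nonzero multiple of $d\zeta(t_0)$. Replacing $T_1$ by $T_1\cap\operatorname{Lie}\ker(Q_1\to S')$ verifies (C3). This is a chart for $(S',U)$.

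### Case B: there is no such $S'$

Put $S'=Q_1$, and take $U',C,B$ as in Lemma 5.1. For the trivial chart, use the same argument with $S'=0$ and $R_1=1$, so that $C=0$.

**The fibres.** Choose linear sections $\iota:\operatorname{Lie}S\to\operatorname{Lie}S'$ and $\iota':\operatorname{Lie}U\to\operatorname{Lie}U'$. Put
$$Y_t=\{(w,v)\in C\times\mathfrak b:\ (\exp\iota z_S(t)+w,\ \iota'z_U(t)+v)\in X_{S',U'}\}.$$
Define $Z_t\subset Y_t$ in the same way from $X_{S',U'}\setminus X^\circ_{S',U'}$. These families are definable, because $z_S$ has finite oscillation.

Let $m=\dim X_{S',U'}-\dim X_{S,U}$. By generic flatness, (C1) and (O1), we may shrink the ball so that the family $(Y_t)$ is flat with fibres of pure dimension $m$, and $\dim Z_t<m$ for all $t$.

Fix $P\gg R_r$. Let $\mathcal R$ be the definable closure of $\mathbb R$, $P$ and the parameters of these families. By (O2), there are only countably many scalings $D$ of $[U,U']$ with radii in $\mathcal R$, up to orders of radii. For each of them, form the standard parts of the total spaces of the families $D^{-1}Y_t$ and $D^{-1}Z_t$.

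Choose a standard $t_0$ outside a meagre set, with the following properties.

* Condition (5) holds at $t_0$. Write $\ell_j=d\zeta_j(t_0)$.
* The space $\Lambda=\ell_1(\mathbb C^e)$ lies in no proper rational subspace of $\mathfrak c$. This is possible because we are not in Case A.
* For each $D$, the fibres $Y^D$ and $Z^D$ of those standard parts over $t_0$ satisfy $\dim Y^D\le m$ and $\dim Z^D<m$.

Both $Y^D$ and $Z^D$ are algebraic by (O4). By (O3),
$$\operatorname{st}(D^{-1}Y_t)=Y^D\qquad\text{for all }t\approx t_0.\tag{6}$$

**The new scales.** By (5), the space
$$L=\ell_1\big(\{\tau:\ell_j\tau\in T_j\text{ for all }j\ge2\}\big)\subset\Lambda$$
is complementary to $T_1$. By Lemma 5.1 and (C1), some $Y_t$ with $|t-t_0|<1/P$ is transverse for $\mathfrak c\to\mathfrak c/L$.

Proposition 4.2 gives a good pair $(0,D)$ for $Y_t$, with radii at least $P$. The width condition, with its standard witnesses fixed, is definable over $\mathcal R$. So $t$ and the radii may be chosen in $\mathcal R$. By (6), $Y^D$ is transverse. Let $T'$ be an admissible subspace of the refined pattern witnessing this.

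**The limiting equations.** Take a transverse component of $Y^D$, and let $W$ be the closure of its image in $C$. Generically $L+T_wW=\mathfrak c$. Put
$$h=z_{S'}-\iota z_S\in\mathfrak c,\qquad a=\operatorname{st}\exp h(t_0).$$
The point $a$ exists because $C$ is compact.

By Lemma 2.4 there are $\tau_0\in\mathbb C^e$ and a smooth point $y_0=(w_0,\xi_0)\in Y^D\setminus Z^D$, at which $Y^D$ is transverse for $T'$, such that $w_0=a+\exp\ell_1\tau_0$. Near $(\tau_0,y_0)$, the set
$$N_0=\{(\tau,w,\xi)\in\mathbb C^e\times Y^D:\ w=a+\exp\ell_1\tau\}$$
is a transversal intersection. Its dimension is $e+m-\dim C=\delta(S',U')$.

**The actual equations.** Put $t=t_0+\tau/R_1$, with $\tau$ finite. Cauchy's estimates give
$$\frac{z_{Q_j}(t)-z_{Q_j}(t_0)}{R_j/R_1}\approx\ell_j\tau,\qquad \exp h(t)\approx a+\exp\ell_1\tau.$$
Near $(\tau_0,y_0)$, consider the definable analytic set
$$N=\{(\tau,w,\xi):(w,D\xi)\in Y_t,\ w=\exp h(t)\}.$$
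By (6) and (O3), it has standard part $N_0$ and pure dimension $\delta(S',U')$. Take a sheet of $N$ close to $(\tau_0,y_0)$. On it, define
$$x'=\big(\exp z_{S'}(t),\ \iota'z_U(t)+D\xi\big).$$
This map takes values in $X^\circ_{S',U'}$, because $y_0\notin Z^D$. If $S'=A$, we have found a point of $V^\circ\cap\Gamma_A$.

**The new chart.** Suppose $S'\ne A$. Use the flag $Q_1<\dots<Q_r=U$, followed by the flag of $D$ up to $U'$. Use the scales $R_j/R_1$, followed by the radii of $D$. Since $P\gg R_r$, condition (C2) holds, and the new limit map on $N_0$ is
$$\zeta'=(\ell_2\tau,\dots,\ell_r\tau,\xi)+\text{constant}.$$

To check (C3), let $(\dot\tau,\dot w,\dot\xi)$ be tangent to $N_0$, with $\ell_j\dot\tau\in T_j$ for $j\ge2$ and $\dot\xi\in T'$. Then $\dot w=\ell_1\dot\tau\in L$. Transversality of $Y^D$ gives $\dot w=0$ and $\dot\xi=0$, and then (5) gives $\dot\tau=0$. Since $\dim N_0=\gamma(S')-\gamma(U')$, condition (C3) follows.

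Finally, $x'$ is generically an immersion into a fibre of $\theta_{S'}$ on $X^\circ_{S',U'}$, and that fibre has dimension $\delta(S',U')$. So the image is Zariski dense by Lemma 2.1. This gives (C1), and completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

A formula involves finitely many abelian varieties. Include them in a countable family closed under products, abelian subvarieties and quotients. All abelian varieties below belong to this family.

Choose a countable algebraically closed field $K\subset\mathbb C$ containing the parameters of the formula. We require that the family, its homomorphisms and the chosen coordinates are defined over $K$. By closing off in countably many steps, we also arrange:

**(K)** For every closed $K$-variety $X\subset\mathfrak a\times A\times\mathbb C^m$, every irreducible analytic component of $X\cap(\Gamma_A\times\mathbb C^m)$ contains a $K$-point.

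In particular, $z$ is $K$-rational if and only if $\exp z$ is.

A *configuration* is a point $\alpha=(z,\exp z,b)\in\Gamma_A\times\mathbb C^m$. Let $Q$ be the largest quotient for which $z_Q$ is $K$-rational, and put
$$\operatorname{rk}\alpha=\dim A-\dim Q,\qquad\Delta(\alpha)=\operatorname{trdeg}_KK(\alpha)-\operatorname{rk}\alpha.$$

**Lemma 7.1.** *Let $X$ be the locus of $\alpha$ over $K$. Every component $N$ of $X\cap(\Gamma_A\times\mathbb C^m)$ through $\alpha$ has dimension $\Delta(\alpha)$ and is Zariski dense in $X$.*

*Proof.* By (K), a quotient coordinate $z_Q$ is constant on $N$ exactly when its value at $\alpha$ is $K$-rational. So (1) gives $\dim\overline N\ge\dim N+\operatorname{rk}\alpha$. On the other hand, the intersection is locally cut out of $X$ by $\operatorname{rk}\alpha$ equations. ∎

An *extension* of $\alpha$ is a configuration $(\alpha,\alpha_1)$. Call $\alpha$ *strong* if no extension has smaller $\Delta$. Write $\alpha/\nu=(z/\nu,\exp(z/\nu),b)$. Write $\alpha\sim\alpha'$ if both are strong and some $K$-isomorphism
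$$\sigma:K(\alpha)^{\rm alg}\to K(\alpha')^{\rm alg}$$
sends $\alpha/\nu$ to $\alpha'/\nu$ for every integer $\nu\ge1$.

A point $\alpha_1=(z_1,\exp z_1)\in\Gamma_B$ is *spanned* by $\alpha$ if $z_1=h(z)+\kappa$, with $h\in\operatorname{Hom}(A,B)\otimes\mathbb Q$ and $\kappa$ rational over $K$. This is equivalent to $\operatorname{rk}(\alpha,\alpha_1)=\operatorname{rk}\alpha$.

The map $\sigma$ sends spanned points to spanned points. If $\alpha$ is strong, every point of $\Gamma_B$ over $K(\alpha)^{\rm alg}$ is spanned. Hence $\sigma$ and its inverse preserve all the relations $\Gamma_B$.

**Lemma 7.2.** *If $\alpha\sim\alpha'$ and $\beta$ extends $\alpha$ with $\Delta(\beta)=\Delta(\alpha)$, then $\beta\sim\beta'$ for some extension $\beta'$ of $\alpha'$. Moreover, only countably many complex numbers are algebraic over some such $K(\beta)$.*

*Proof.* By strongness, any new coordinates of $\beta$ in the factor $\mathbb C^m$ are algebraic over the others, and we may omit them. We may also subtract $K$-points and spanned points, and pass to abelian subvarieties. This reduces us to
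$$\beta=(\alpha,\alpha_1),\quad\alpha_1\in\Gamma_B,\quad\operatorname{rk}\alpha=\dim A,\quad\operatorname{rk}\beta=\dim A+\dim B.$$
Let $V$ be the locus of $\alpha_1$ over $K(\alpha)^{\rm alg}$. Then $\dim V=\dim B$, and $V$ is rotund because $\alpha$ is strong.

By (1) and (2), $\alpha_1$ is isolated in $V\cap\Gamma_B$. There are countably many possible $V$, so the second assertion follows.

For the first assertion, use induction on $\dim B$, the case $B=0$ being trivial. If $\dim V_Q=\dim Q$ for some $Q\ne0,B$, extend first by $(\alpha_1)_Q$ and then by $\alpha_1$. So we may assume that $V$ is perfectly rotund.

*Division points.* Let $X$ be the locus of $\beta$ over $K$. Its image in $A\times B$ lies in no proper coset, so the sum map from some power of $X$ to $A\times B$ is dominant. Therefore $H_1(X^{\rm sm},\mathbb Z)$ has image of finite index in $H_1(A\times B,\mathbb Z)$.

It follows that the preimage of $X$ under multiplication by $\nu$ has a bounded number of components. Choose $\nu$ maximizing this number, and replace $\alpha,\alpha',\beta$ by $\alpha/\nu,\alpha'/\nu,\beta/\nu$. All further preimages of the new locus $X$ are irreducible. So it suffices to find an extension $\beta'$ of $\alpha'$ with locus $X$. Such a $\beta'$ is strong, since $\Delta(\beta')=\Delta(\alpha')$.

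*If $z_1$ is constant on $V$,* then $V=\{z_1\}\times B$. Take $\alpha_1'=(\sigma z_1,\exp\sigma z_1)$. The rank depends only on the $K$-locus of the Lie algebra coordinates, so $\operatorname{rk}(\alpha',\alpha_1')=\operatorname{rk}\beta$. Strongness of $\alpha'$ now forces $\alpha_1'$ to be generic in $V^\sigma$ over $K(\alpha')^{\rm alg}$, as required.

*Otherwise,* Theorem 2 applies to $V^\sigma$. Lemmas 7.1 and 2.1 give a dense open set $X^\circ$ defined over $K$. In it, every germ of the intersection with the graph is smooth of dimension $\Delta(\beta)$ and Zariski dense in $X$. The variety $\{\alpha'\}\times V^\sigma$ contains a $K$-generic point of $X$, so it meets $X^\circ$. Theorem 2 gives an extension $\beta'\in X^\circ$ of $\alpha'$.

Let $X'\subset X$ be the locus of $\beta'$. By Lemma 7.1, its intersection with the graph has dimension
$$\Delta(\beta')\ge\Delta(\alpha')=\Delta(\beta)$$
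at $\beta'$. So $X'$ contains one of the Zariski dense germs, and $X'=X$. ∎

We now check that $\sim$ gives a back-and-forth system on the coordinates in $\mathbb C^m$. Let $\alpha\sim\alpha'$ and $b\in\mathbb C$.

If $(\alpha,b)$ has an extension with the same $\Delta$ as $\alpha$, apply Lemma 7.2. Otherwise $b$ is transcendental over $K(\alpha)$, and $(\alpha,b)$ is strong. By the countability assertion of Lemma 7.2, some $b'$ has the same two properties over $\alpha'$. Then $(\alpha,b)\sim(\alpha',b')$.

Finally, let $b\notin K$. For any extension $\beta$ of the configuration $(b)$, the component in Lemma 7.1 contains both $\beta$ and a $K$-point. So $\Delta(\beta)\ge1$, and $(b)$ is strong. Hence $(b)\sim(b')$ for all $b,b'\notin K$, and these elements satisfy the same formulas over $K$.

The set defined by our formula therefore contains all of $\mathbb C\setminus K$ or none of it. ∎
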